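\documentclass[oneside,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Arbitrary long-time dynamics for the Euler equations]{Arbitrary long-time dynamics of vortex configurations for the incompressible Euler equations in $\R^2$}
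\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask what a smooth, compactly supported vorticity $\omega$ can do as $t\to\infty$ under the unforced Euler equations in the plane. We prove that, up to a small perturbation, it can reproduce any finite-dimensional dynamics. Given a vector field $X$ on a closed manifold $M$, we find a field $Y$ arbitrarily $C^1$-close to $X$, circulations $m_1,\dots,m_N$ and an embedding $P$ of $M$ into the configurations of $N$ points, such that every orbit $q(\cdot)$ of $Y$ is traced by a solution:
$$
t\,\omega\big(\sqrt t\,e^{i\theta(t)}x,\,t\big)=\sum_{j=1}^N m_j\,\delta_0\big(x-P_j(q(\tau\log t))\big)+o(1)\quad\hbox{as }t\to\infty .
$$
This behaviour is attracting. It persists when the vortices are perturbed, subject to one necessary relation between their circulations. In particular, the rescaled vorticity can approach a hyperbolic strange attractor. We also obtain collapses of point vortices with arbitrary dynamics of the shape.
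\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the range of behaviours that an ideal incompressible fluid in the plane can have as $t\to\infty$. We identify $\R^2$ with $\CC$ and write the Euler equations for the vorticity as
\begin{equation}\label{euler}
\omega_t+v\cdot\nabla\omega=0,\qquad v(x,t)=\frac{i}{2\pi}\int_{\R^2}\frac{\omega(y,t)}{\bar x-\bar y}\,dy .
\end{equation}
A bounded, compactly supported initial vorticity generates a unique global solution, which is smooth if the datum is smooth \cite{Yud,MB}.

\medskip
We work with sums $\omega=\omega_1+\dots+\omega_N$ of \emph{vortices}, each of one sign and transported by $v$. Their circulations and centres are $m_j=\int\omega_j$ and $\xi_j(t)=m_j^{-1}\int x\,\omega_j$. It is convenient to start at $t=1$, with data such as
\begin{equation}\label{data}
\omega_j(x,1)=\frac{m_j}{\ve^2}\,W_j\Big(\frac{x-\mathring\xi_j}{\ve}\Big).
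\end{equation}
Here $W_j$ is a \emph{profile}, that is, a bounded, compactly supported, nonnegative function with $\int W_j=1$ and $\int yW_j=0$. As $\ve\to0$, on bounded time intervals without collisions, the centres follow the Kirchhoff--Routh system
\begin{equation}\label{KR}
\dot\xi_j=\V_j(\xi):=i\sum_{k\ne j}\frac{\gamma_k}{\bar\xi_j-\bar\xi_k},\qquad \gamma_k=\frac{m_k}{2\pi};
\end{equation}
see \cite{MP,DDMW}.

\medskip
Much less is known on infinite time intervals. D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP1} built a solution that stays concentrated for all $t\ge1$ and separates into two travelling vortex pairs. Zbarsky \cite{Zb} proved that three vortices can follow a self-similar expanding spiral forever, and solutions of this kind with cores of size $O(\ve)$ were constructed in \cite{DDMP2}. In these examples the motion becomes simple in the limit. One would like to know whether this is the rule, so that a list of simple final states could describe all solutions.

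\medskip
There is a natural scale at which to ask this question. Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL} showed that $t^{2\alpha}\omega(t^\alpha x,t)$ converges weakly to a multiple of $\delta_0$ for every $\alpha>\frac12$. At $\alpha=\frac12$ the solutions of \cite{Zb} converge, modulo rotations, to three Dirac masses. We show that at this critical scale \emph{every} smooth flow on a closed manifold occurs, up to a small perturbation, and that it occurs as an attractor. We write $\varphi_Y^s$ for the flow of a vector field $Y$. Two configurations of $N$ labelled points are called \emph{similar} if they differ by a translation, a rotation and a dilation.

\begin{theorem}\label{main}
Let $X$ be a smooth vector field on a closed manifold $M$, and let $\delta>0$. There exist nonzero circulations $m_1,\dots,m_N$ with $m_1=1$, $\sum_{j\ge2}|m_j|<\delta$ and
\begin{equation}\label{Q}
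\sum_{j<k}m_jm_k=0,
\end{equation}
constants $\tau,c_0,\delta_*>0$, a vector field $Y$ with $\|Y-X\|_{C^1}<\delta$, and a $C^1$ embedding $P=(P_1,\dots,P_N)$ of $M$ into the configurations of $N$ distinct points, no two values of which are similar, such that the following holds for every $b\in(0,\frac12)$.

\smallskip
\textup{(a)} Let $W_1,\dots,W_N$ be any profiles. For all small $\ve>0$ and every $q\in M$ there are points $\mathring\xi_j$ and a real function $\theta(t)$ such that the solution of \eqref{euler} with data \eqref{data} satisfies, for all $t\ge1$,
\begin{gather}
\supp\omega_j(\cdot,t)\subset\big\{x:\ |x-\xi_j(t)|\le 2\ve^{b}\,t^{\frac{1-b}2}\big\},\label{conf}\\
\big|\xi_j(t)-\sqrt t\,e^{i\theta(t)}P_j\big(\varphi_Y^{\tau\log t}(q)\big)\big|\le C\ve^2\,t^{\frac12-c_0}.\label{track}
\end{gather}
If all the $W_j$ are radial and nonincreasing, then in addition $\omega_j(\cdot,t)$ is within $C\ve$ in $L^1$ of a translate of $\omega_j(\cdot,1)$. The constant $C$ is independent of $\ve$, $q$ and $t$.

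\smallskip
\textup{(b)} Let $A\ge1$ and let $\ve>0$ be small. Consider any vortices such that
\begin{equation}\label{class}
\|\omega_j(\cdot,1)\|_{L^\infty}\le A\ve^{-2},\qquad \diam\supp\omega_j(\cdot,1)\le A\ve ,
\end{equation}
whose circulations are within $\delta_*$ of the $m_j$ and satisfy \eqref{Q}, and whose centres satisfy $\dist(\xi(1),P(M))<\delta_*$. Then \eqref{conf} holds for all $t\geq1$, and
$$
\xi_j(t)=\sqrt t\,e^{i\theta(t)}\tilde P_j\big(\varphi_{\tilde Y}^{\tau\log t}(q)\big)+O\big(t^{\frac12-c_0}\big)
$$
for some $q\in M$, some $\theta(t)$, and some $\tilde Y$, $\tilde P$ with the properties stated above for $Y$, $P$.
\end{theorem}

Thus every phenomenon that survives $C^1$-small perturbations, such as a horseshoe, a hyperbolic strange attractor or an Anosov flow, appears in the long-time behaviour of \eqref{euler}. For example, if $X$ generates the geodesic flow of a closed hyperbolic surface and $\delta$ is small, then \emph{all} the solutions in (b) are asymptotic to orbits of Anosov flows. No symmetry is imposed, and the vortices may be smooth or may be patches.

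\medskip
Since the vortices $\omega_2,\dots,\omega_N$ are weak, such behaviour is found next to any vorticity of one sign, for instance next to a monotone radial steady state.

\begin{corollary}\label{cor1}
Let $W$ be a smooth profile and $q\in M$. There is $\mathring\omega\in C_c^\infty(\R^2)$, with $\|\mathring\omega-W\|\le\delta\|W\|$ in every translation invariant norm, whose solution satisfies
\begin{equation}\label{weak}
t\,\omega\big(\sqrt t\,e^{i\theta(t)}x,t\big)-\sum_{j=1}^Nm_j\,\delta_0\big(x-P_j(\varphi_Y^{\tau\log t}(q))\big)\rightharpoonup0\quad\hbox{as }t\to\infty
\end{equation}
for some $\theta(t)$. If $Y$ has no zeros, then $t\,\omega(\sqrt t\,x,t)$ has no limit, even modulo rotations.
\end{corollary}

Three point vortices can only collapse self-similarly; see \cite{CWW}, where it is noted that no such statement was known for more vortices. In general it fails, even asymptotically.

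\begin{corollary}\label{cor2}
For every $q\in M$, system \eqref{KR} has a solution on $t<0$ of the form
$$
\xi_j(t)=\sqrt{|t|}\,e^{i\theta(t)}\,\overline{P_j\big(\varphi_Y^{\tau\log|t|}(q)\big)} ,
$$
in which all the vortices collide at $t=0$.
\end{corollary}

\begin{remark}
Condition \eqref{Q} cannot be dropped, because $\sum_{j<k}m_jm_k\log|\xi_j-\xi_k|$ stays bounded while all the distances are comparable to $\sqrt t$. The dynamics of $Y$ is seen after rescaling and in logarithmic time. In our construction $N$ is very large, and $\tau$ and the diameter of $P(M)$ are very small. Unlike \cite{DDMP1,DDMP2}, we do not claim that the supports keep size $O(\ve)$.
\end{remark}

The closest universality theorem is due to Torres de Lizaur \cite{TdL}, who built on work of Tao \cite{Tao}. He embeds a small perturbation of any flow into the Euler equations on a compact Riemannian manifold of high dimension, which is designed for that flow. In Theorem \ref{main} the domain is the Euclidean plane, and only the initial vorticity is chosen. For the non-decaying, scale-invariant solutions of \eqref{euler}, dense orbits were recently found in \cite{Sul}.

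\medskip
Other descriptions of vortex configurations for all time include stability theorems in symmetry classes \cite{CJY,AJY} and in bounded domains \cite{CW}, and the leapfrogging patches of \cite{HHM}. Confinement of general configurations over long finite times is proved in \cite{Mey}. Generic growth of small scales, a different aspect of long-time behaviour, is proved in \cite{AS}.

\medskip
Two parts of our argument adapt known ideas. Realizing vector fields on invariant manifolds is a method from the theory of parabolic equations and networks \cite{Pol,Vak}. The confinement estimate of Section \ref{sec:conf} follows Zbarsky \cite{Zb}, who refined the moment method of \cite{ISG} and anticipated that his argument would extend to any stably expanding system. The main new point is the construction, in Sections \ref{sec:rows} and \ref{sec:traj}, of stably expanding systems with prescribed dynamics. The next section outlines the proof.

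\section{Scheme of the proof}\label{sec:scheme}

System \eqref{KR} is Hamiltonian, but in similarity variables it is dissipative and can have attractors. We build an attracting invariant manifold that carries the desired flow. We then show that the finite size of the vortices produces an error which decays exponentially in $\log t$.

\subsection{Realizing a vector field}
Fix $M$, $X$, $\delta$ and a Riemannian metric on $M$. Choose $L>0$ such that $\|D\varphi_Y^s\|\le e^{L|s|}$ whenever $\|Y-X\|_{C^1}<\delta$.

\begin{definition}\label{def}
A smooth vector field $Z$ on a manifold $U$ \emph{realizes $X$ at rate $\tau>0$} if there are a compact invariant $C^1$ submanifold $\Sigma$, and a smooth map $\pi$ from a neighbourhood of $\Sigma$ to $M$, such that:
\begin{enumerate}
\item[(i)] $\pi|_\Sigma$ is a diffeomorphism onto $M$, and the $C^1$ field $Y=\tau^{-1}(D\pi\,Z)\circ(\pi|_\Sigma)^{-1}$ satisfies $\|Y-X\|_{C^1}<\delta$;
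\item[(ii)] for some $c_0>L\tau$, the linearized flow on $TU|_\Sigma/T\Sigma$ has norm $O(e^{-c_0s})$ as $s\to\infty$.
\end{enumerate}
\end{definition}

We use the following persistence theorem \cite{Fen,HPS}. If a compact invariant $C^1$ manifold of a $C^1$ vector field is normally contracted at an exponential rate that exceeds the tangential rates, then every $C^1$-close field has an invariant manifold $C^1$-close to it, which is the maximal invariant set in a fixed neighbourhood. Condition (ii) says that the norm is less than $e^{-L\tau s}$ for one $s>0$, so it persists too. Hence \emph{realizing $X$ is a $C^1$-open property, with the same $\tau$ and $\pi$}.

\medskip
The next two statements are proved in Appendix \ref{app}. There, and in Sections \ref{sec:rows} and \ref{sec:traj}, limits and error terms are understood to hold with all derivatives on compact sets.

\begin{lemma}\label{slow}
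Let $U\subset\R^d$ be open, let $h:U\to\R^k$ be smooth, and let $\mathcal A$ be a matrix whose eigenvalues have negative real parts. Consider smooth systems
$$
x'=\eta f_\eta(x,y),\qquad y'=g_\eta(x,y),
$$
where $f_\eta\to f$ and $g_\eta\to\mathcal A(y-h(x))$ on $U\times\R^k$ along a sequence $\eta\downarrow0$. If $f(x,h(x))$ realizes $X$ at rate $\tau$, then for small $\eta$ the system realizes $X$ at rate $\eta\tau$.
\end{lemma}

\begin{proposition}\label{network}
There are $n\ge1$, a real symmetric matrix $(S_{jk})$ and nonzero real numbers $\mu_k$ such that $X$ is realized by the system
\begin{equation}\label{net}
v_j'=v_j^2+\sum_{k=1}^nS_{jk}\mu_kv_k,\qquad j=1,\dots,n .
\end{equation}
\end{proposition}

We need $S$ to be symmetric because the vortex interactions that will produce it are reciprocal.

\subsection{Vortices in a linear flow}
A small cluster of vortices at a stagnation point of the similarity flow is governed by
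\begin{equation}\label{lin}
z_j'=(\nu-1)\im z_j-i\big(\re z_j+a\im z_j\big)+i\sum_{k\ne j}\frac{\gamma_k}{\bar z_j-\bar z_k},
\end{equation}
where $\nu>2$ measures the rotation and $a>0$ the compression.

\begin{proposition}\label{linear}
Let $\nu=3\cdot2^K$, with $K$ any sufficiently large integer, and let $a>0$. There are finite collections of nonzero circulations for which \eqref{lin} realizes $X$ at arbitrarily small rates.
\end{proposition}

This is the core of the proof and occupies Section \ref{sec:rows}. The variables $v_j$ will be the displacements of $n$ very weak vortices, placed at degenerate stagnation points of a stable row of vortices. They interact both directly and through the response of the row. To prescribe that response we insert small clusters into the row. Each cluster has one nearly neutral mode, whose velocity field vanishes \emph{exactly} at all the earlier vortices and takes prescribed values at the $n$ stagnation points. It therefore adds a prescribed matrix of rank one to the response, and the row remains stable.

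\subsection{Vortex trajectories}
For a solution of \eqref{KR} set
\begin{equation}\label{simvar}
z_j=\frac{\xi_j-\xi_1}{\xi_2-\xi_1},\qquad \ell=\frac{|\xi_2-\xi_1|^2}{t},\qquad s=\log t .
\end{equation}
Then $z_1=0$, $z_2=1$ and, with $\Lambda=\V_2(z)-\V_1(z)$,
\begin{equation}\label{sim}
\ell\,z_j'=\V_j(z)-\V_1(z)-\Lambda z_j\quad(j\ge3),\qquad \ell'=2\re\Lambda-\ell .
\end{equation}
Under \eqref{Q}, the Hamiltonian $H=\sum_{j<k}\gamma_j\gamma_k\log|z_j-z_k|$ is a first integral of \eqref{sim}. Also $(\sum\gamma_k)^2=\sum\gamma_k^2>0$, so the centre of vorticity $x_c$ is defined, and
\begin{equation}\label{recon}
\xi_j=x_c+\sqrt t\,e^{i\theta}\,\mathsf P_j(z,\ell),\qquad
\mathsf P_j=\sqrt\ell\,\Big(z_j-\frac{\sum\gamma_kz_k}{\sum\gamma_k}\Big),\qquad\theta=\arg(\xi_2-\xi_1).
\end{equation}

\begin{theorem}\label{pv}
There are circulations as in Theorem \ref{main} and a number $H_0$ such that \eqref{sim}, restricted to a regular part of $\{H=H_0\}$, realizes $X$ at a rate $\tau<1/(4L)$. The map $\pi$ depends only on $z$.
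\end{theorem}

We prove this in Section \ref{sec:traj}, by placing the cluster of Proposition \ref{linear} at a stagnation point of three expanding vortices.

\subsection{Construction of a solution}
In Section \ref{sec:conf} we show that the vortices stay confined as long as their centres separate like $\sqrt t$. The centres then solve \eqref{sim} with an error $O(\ve^2e^{-s/2})$. In Section \ref{conclusion} we deduce that they converge to an orbit on the attracting manifold, and we use Brouwer's theorem to reach any prescribed orbit.

\section{Vortex Rows in a Linear Flow}\label{sec:rows}

Introduce the holomorphic functions $V_j(z)=-z_j+\sum_{k\ne j}\gamma_k/(z_j-z_k)$. Then \eqref{lin} reads
\begin{equation}\label{lin2}
\re z'=\im V(z)+\nu\im z,\qquad \im z'=\re V(z)-a\im z ,
\end{equation}
so every real solution of $V(x)=0$ is an equilibrium.

\subsection{Rows and sites}
A \emph{pattern} consists of positive circulations $\gamma_i$ at distinct real points $x_i$ with $V(x)=0$. Its Jacobian $J=DV(x)$ is given by
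$$
(Je)_i=-e_i-\sum_{k\ne i}\gamma_k\frac{e_i-e_k}{(x_i-x_k)^2}.
$$
It is self-adjoint for $\langle e,f\rangle=\sum\gamma_ie_if_i$, and
\begin{equation}\label{Jfacts}
J\le-1,\qquad J\mathbf 1=-\mathbf 1,\qquad Jx=-2x .
\end{equation}
A \emph{row} is a pattern for which all eigenvalues of $J$ are larger than $-\nu$. The \emph{field} of a pattern is
$$
F(x)=-x+\sum_i\frac{\gamma_i}{x-x_i}.
$$
A \emph{site} is a real zero $p$ of $F$, and its \emph{slope} is $-F'(p)\ge1$. Given sites $p_1,\dots,p_n$ of a row, we define the symmetric \emph{response matrix}
\begin{equation}\label{resp}
R_{jk}=\big\langle G_j,(J+\nu)^{-1}G_k\big\rangle,\qquad G_j=\big((x_i-p_j)^{-2}\big)_i .
\end{equation}
Our basic operation is to \emph{plant} a small copy of a pattern at a site.

\begin{lemma}\label{plant}
Let $p$ be a site of slope $\kappa$ of a row. Let circulations $c_j$ at points $u_j$ form a pattern, with Jacobian $J_c$ and field $F_c$. For small $\eta>0$ there is a pattern consisting of the old circulations $\gamma_i$ at points $x_i+O(\eta^2)$ and new circulations $\eta^2\kappa c_j$ at points $p+\eta u_j(\eta)$, with $u_j(0)=u_j$. Its Jacobian and field satisfy
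\begin{equation}\label{tri}
J_\eta\to J_0=\begin{pmatrix}J&0\\ *&\kappa J_c\end{pmatrix},\qquad F_\eta\to F\ \hbox{ away from }p\hbox{ and the }x_i,\qquad \frac{F_\eta(p+\eta w)}{\eta\kappa}\to F_c(w).
\end{equation}
The old positions, $u(\eta)$ and $J_\eta$ are smooth in $\eta\ge0$, in $c$, and in any parameters on which the row depends smoothly.
\end{lemma}

\begin{proof}
Write the old positions as $x_i+\eta y_i$ and divide the equilibrium equations by $\eta$. They extend smoothly to $\eta=0$, where they become
$$
Jy=0,\qquad \sum_i\frac{\gamma_iy_i}{(p-x_i)^2}+\kappa\Big(-u_j+\sum_{k\ne j}\frac{c_k}{u_j-u_k}\Big)=0 .
$$
Their derivative in $(y,u)$ is $J_\eta$, and $J_0$ is invertible by \eqref{Jfacts}. The implicit function theorem gives a smooth solution with $y=O(\eta)$, and \eqref{tri} follows.
\end{proof}

By \eqref{tri}, the old sites other than $p$ persist with nearly the same slopes. Each site of $F_c$ of slope $\kappa_c$ gives a new site of slope close to $\kappa\kappa_c$.

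\subsection{Prescribing the response}
Within this section $N$ denotes the number of vortices in a planted cluster.

\begin{lemma}\label{mediator}
For each $N\ge3$ there is an open interval $I_N\ni\nu/N$, depending only on $\nu$ and $N$, with the following property. Let a row of $N_0$ vortices, distinct sites $p_0,p_1,\dots,p_n$ and a vector $v\in\R^n$ depend smoothly on a parameter $\lambda$ in a compact cube. Suppose that the slope $\kappa$ of $p_0$ lies in $I_N$ and that
\begin{equation}\label{size}
N\ge2(N_0+n)+3 .
\end{equation}
Then for small $\eta>0$ one can plant $N$ vortices at $p_0$, smoothly in $\lambda$, so that the result is a row whose response matrix at the perturbed sites $p_1,\dots,p_n$ tends to $R+vv^T$ as $\eta\to0$, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
\textbf{Step I: The limit problem.}
The zeros of the Hermite polynomial of degree $N$ form a pattern with $c=\mathbf 1$, by Hermite's differential equation. Since $J_c$ is invertible, there is a pattern $u=u(c)$ for all $c$ near $\mathbf 1$. Put $D_j=\prod_{k\ne j}(u_j-u_k)$. By Lagrange interpolation,
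\begin{equation}\label{lagr}
\sum_j\frac{\phi(u_j)}{D_j}=\hbox{the coefficient of }w^{N-1}\hbox{ in }\phi(w),\qquad\hbox{if }\deg\phi\le N-1 .
\end{equation}
In terms of divided differences, a polynomial $\phi$ satisfies
$$
\phi(u_k)=\phi(u_j)+\phi'(u_j)(u_k-u_j)+\phi[u_j,u_j,u_k]\,(u_k-u_j)^2 .
$$
Insert this, with $\phi(w)=w^l$, into the definition of $J_c$. Use $\sum_{k\ne j}c_k/(u_j-u_k)=u_j$, and add and subtract the term $k=j$. The result is
\begin{equation}\label{Jpoly}
(J_cu^l)_j=-(l+1)u_j^l-\tbinom l2c_ju_j^{l-2}+\phi_l(u_j),
\end{equation}
where $\phi_l(w)=\sum_kc_k\,\phi[w,w,u_k]$ has degree at most $l-2$. In particular we recover the classical fact \cite{Cal} that $J_{\mathbf 1}$ has eigenvalues $-1,\dots,-N$.

Let $e_j=1/(c_jD_j)$. For $2\le l\le N-1$, self-adjointness together with \eqref{lagr} and \eqref{Jpoly} gives
\begin{equation}\label{E0}
\sum_jc_ju_j^l\big((\kappa J_c+\nu)e\big)_j=(\nu-\kappa N)\,\delta_{l,N-1}-\kappa\tbinom l2\sum_j\frac{(c_j-1)u_j^{l-2}}{D_j}.
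\end{equation}
Fix $c_{N-1}=c_N=1$. The $N-2$ expressions \eqref{E0} vanish at $c=\mathbf 1$, $\kappa=\nu/N$. At that point their derivative in $(c_1,\dots,c_{N-2})$ is a Vandermonde matrix, up to nonzero factors in its rows and columns. Hence they have a nondegenerate zero $c(\kappa)$ for $\kappa$ in an open interval $I_N\ni\nu/N$. We shrink $I_N$ so that $\kappa J_{c(\kappa)}$ has $N-1$ eigenvalues larger than $-\nu$.

\medskip
\noindent\textbf{Step II: An exact eigenvector.}
Plant the pattern $(c,u(c))$ at $p_0$. From now on $u_j=u_j(\eta)$, the new vortices are at $x_j=p_0+\eta u_j$, and the old vortices and the sites $p_1,\dots,p_n$ are taken at their perturbed positions. Let $Q(x)=\prod_j(x-x_j)$, the product being over the new vortices. By Hermite interpolation there is a unique polynomial $\Pi$ of degree at most $2(N_0+n)$ such that
$$
\Pi(p_0)=1,\qquad \Pi=\Pi'=0\ \hbox{ at the old vortices},\qquad \Pi(p_k)=0,\ \ \Pi'(p_k)=-v_kQ(p_k)\ \ (1\le k\le n).
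$$
Define a vector $e$ which vanishes on the old vortices and equals $e_j=\Pi(x_j)/(c_jD_j)$ on the new ones. Then $\gamma_je_j=\kappa\eta^{N+1}\Pi(x_j)/Q'(x_j)$, so partial fractions give
$$
\sum_j\frac{\gamma_je_j}{(x-x_j)^2}=-\kappa\eta^{N+1}\Big(\frac\Pi Q\Big)'(x).
$$
Evaluating at the old vortices and at the sites, we find that
\begin{equation}\label{dark}
J_\eta e=0\ \hbox{ on the old vortices},\qquad \langle G_k,e\rangle=\kappa\eta^{N+1}v_k .
\end{equation}
Moreover $\deg\Pi\le N-3$ by \eqref{size}, so \eqref{lagr} gives $\langle\mathbf 1,e\rangle=\langle x,e\rangle=0$. Set
$$
\varsigma=\frac{\kappa\eta^{2N}}{\sum_jc_je_j^2},\qquad \rho=(J_\eta+\nu-\varsigma)e .
$$
By \eqref{dark}, $\rho$ vanishes on the old vortices. By \eqref{Jfacts}, $\rho$ is orthogonal to $\mathbf 1$ and $x$. Thus, for $\eta>0$, the equations
$$
\sum_jc_ju_j^l\rho_j=0
$$
hold automatically for $l=0,1$. For $2\le l\le N-1$ their left-hand sides are smooth up to $\eta=0$, where they reduce to \eqref{E0}. The implicit function theorem gives a smooth solution $c(\eta,\lambda)$ with $c(0,\lambda)=c(\kappa)$. For this choice all $N$ equations hold, so $\rho=0$. Hence $e$ is an eigenvector of $J_\eta$ with eigenvalue $-\nu+\varsigma>-\nu$.

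\medskip
\noindent\textbf{Step III: The response.}
By \eqref{tri} and the choice of $I_N$, all other eigenvalues of $J_\eta$ stay above $-\nu$ by a fixed amount. So the new pattern is a row. Since $\langle e,e\rangle=\kappa\eta^2\sum c_je_j^2$, the contribution of $e$ to \eqref{resp} is, by \eqref{dark},
$$
\frac{\langle G_j,e\rangle\langle G_k,e\rangle}{\varsigma\langle e,e\rangle}=v_jv_k .
$$
The remaining contribution is $\langle G_j,f(J_\eta)G_k\rangle$, where $f(\zeta)=0$ near $-\nu$ and $f(\zeta)=1/(\zeta+\nu)$ near the other eigenvalues. By the Cauchy integral formula $f(J_\eta)\to f(J_0)$. The latter matrix is lower block triangular, with upper left block $(J+\nu)^{-1}$. The vectors $G_j$ stay bounded, and the weights of the new vortices in $\langle\cdot,\cdot\rangle$ tend to zero. Therefore this contribution tends to $R_{jk}$.
\end{proof}

\subsection{A family of rows}
Let $n$, $S$ and $\mu_k$ be given by Proposition \ref{network}. For a row with sites $p_1,\dots,p_n$ put
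$$
\kappa_j=-F'(p_j),\qquad d_j=F''(p_j),\qquad C_{jk}=\frac1{(p_j-p_k)^2}-R_{jk}\ \ (j\ne k),\qquad C_{jj}=-R_{jj}.
$$

\begin{lemma}\label{family}
Let $\nu=3\cdot2^K$ with $K\ge K_0(n)$, and let $\delta_1>0$. There is a smooth family of rows with sites $p_1,\dots,p_n$, parametrized by $\lambda$ in a cube $[\lambda_*,\frac12]^n$, such that:
\begin{enumerate}
\item[(i)] $\kappa_j>\nu$ if $\lambda_j=\lambda_*$, and $\kappa_j<\nu$ if $\lambda_j=\frac12$;
\item[(ii)] $d_j>0$;
\item[(iii)] $|d_jd_kC_{jk}+S_{jk}|<\delta_1$ for $j\ne k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pattern made of one unit vortex at $0$ has $J_c=-1$ and two sites $\pm1$ of slope $2$. We call planting it \emph{splitting}. Start from the empty row, whose only site has slope $1$ and is said to have generation $0$. Splitting a site of generation $k$ produces two sites of generation $k+1$. If the successive scales are small, the sites of generation $k$ have slopes as close to $2^k$ as we wish.

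Split one site in each of the generations $0,\dots,K-n-1$. This leaves a free site in each of the generations $1,\dots,K-n-1$. Then split one site of generation $K-n$, and all its descendants, until generation $K$ is reached. We have used fewer than $K+2^n$ vortices, and we have at least $n$ sites of generation $K$.

At the $j$-th of these sites, $1\le j\le n$, plant the pattern with circulation $1-\lambda_j$ at $-\lambda_j$ and circulation $\lambda_j$ at $1-\lambda_j$. Its Jacobian has eigenvalues $-1$ and $-2$, by \eqref{Jfacts}. At its rightmost site $F_c''>0$. The slope of this site is $\frac52$ for $\lambda_j=\frac12$. As $\lambda_j\to0$ the site is at $1+\sqrt{\lambda_j/2}+O(\lambda_j)$, and its slope tends to $4$. Fix $\lambda_*\in(0,\frac12)$ for which the slope exceeds $3$, and let $p_j$ be the corresponding site after planting. If the scales are small, (i) and (ii) hold. By \eqref{tri}, the eigenvalues of $J$ are close to numbers $-2^k$ with $k\le K+1$. So we have a row, with at most $K+2^n+2n$ vortices.

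Let $T(\lambda)$ be the symmetric matrix with off-diagonal entries $C_{jk}+S_{jk}/(d_jd_k)$ and with a constant diagonal so large that $T$ is positive definite on the cube. The columns $v^{(1)},\dots,v^{(n)}$ of $T^{1/2}$ are smooth in $\lambda$, and $T=\sum_lv^{(l)}(v^{(l)})^T$.

For $l=1,\dots,n$ in turn, apply Lemma \ref{mediator} with the vector $v^{(l)}$, at the free site of generation $2(n-l)+1$, and with
$$
N=N_l=3\cdot2^{K-2n-1}\,4^l .
$$
These sites exist if $K\ge3n$. The slope of the $l$-th one lies in $I_{N_l}$ if all earlier scales are small, because $\nu/N_l=2^{2(n-l)+1}$. Before the $l$-th application the row has at most $K+2^n+2n+N_l/3$ vortices. Hence \eqref{size} holds as soon as $N_1/3\ge2(K+2^n+3n)+3$, which is true for large $K$. With small enough scales, these applications preserve (i) and (ii), and they change $C$ into $C-T$ up to an arbitrarily small error. This gives (iii).
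\end{proof}

\subsection{Proof of Proposition \ref{linear}}
Choose $\delta_1$ so that \eqref{net} still realizes $X$ when the entries of $S$ are changed by less than $\delta_1$. Take the family of Lemma \ref{family}, and define the following functions of $\lambda$:
$$
g_j=d_j^2\mu_j,\qquad b_j=-(S_{jj}+d_j^2C_{jj})\mu_j .
$$
Add to the row $n$ weak vortices with circulations $\eta g_j$. For $\eta=0$, placing them at the $p_j$ gives a solution of $V=0$. Its Jacobian is block triangular, with diagonal blocks $J$ and $-\mathrm{diag}(\kappa_j)$. Hence for small $\eta$ there is a nearby real equilibrium, smooth in $(\eta,\lambda)$. At the $j$-th weak vortex $\partial V_j/\partial z_j=-\kappa_j+O(\eta)$. By (i) and the Poincar\'e--Miranda theorem, we can choose $\lambda=\lambda_\eta$ so that
$$
\frac{\partial V_j}{\partial z_j}=-\nu+\eta b_j,\qquad j=1,\dots,n .
$$
We pass to a sequence $\eta\to0$ along which $\lambda_\eta$ converges, and evaluate all coefficients below at the limit.

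Write the displacement from this equilibrium as $\eta^2w$ for the vortices of the row, and as $\eta\zeta_j=\eta(u_j+iy_j)$ for the weak vortices. Taylor's formula gives
\begin{align*}
V_{\rm row}&=\eta^2\Big[Jw+\sum_kg_k\zeta_kG_k+o(1)\Big],\\
V_j&=-\eta\nu\zeta_j+\eta^2\Big[b_j\zeta_j+\sum_{k\ne j}\frac{g_k\zeta_k}{(p_j-p_k)^2}+\langle G_j,w\rangle+\frac{d_j}2\zeta_j^2+o(1)\Big].
\end{align*}
Therefore \eqref{lin2} becomes
\begin{align*}
u_j'&=\eta\Big[b_jy_j+\sum_{k\ne j}\frac{g_ky_k}{(p_j-p_k)^2}+\langle G_j,\im w\rangle+d_ju_jy_j+o(1)\Big],\\
y_j'&=-\nu u_j-ay_j+o(1),\\
\re w'&=(J+\nu)\im w+\sum_kg_ky_kG_k+o(1),\\
\im w'&=J\re w-a\im w+\sum_kg_ku_kG_k+o(1).
\end{align*}
The limit equations for $(y,w)$ are linear. Their eigenvalues are $-a$ and the roots $\zeta$ of $\zeta^2+a\zeta=\beta(\beta+\nu)$, where $\beta\in(-\nu,-1]$ is an eigenvalue of $J$. All of these have negative real parts. At the rest point of these equations,
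$$
y=-\frac\nu au,\qquad \im w=-(J+\nu)^{-1}\sum_kg_ky_kG_k .
$$
The reduced field of Lemma \ref{slow} is thus
$$
u_j'=-\frac\nu a\Big[b_ju_j+\sum_kC_{jk}g_ku_k+d_ju_j^2\Big].
$$
In the variables $v_j=-d_ju_j$ it reads
$$
\frac a\nu\,v_j'=v_j^2+S_{jj}\mu_jv_j-\sum_{k\ne j}d_jd_kC_{jk}\,\mu_kv_k ,
$$
and by (iii) it realizes $X$. Lemma \ref{slow} shows that \eqref{lin} realizes $X$ at a rate proportional to $\eta$. \qed

\section{Point Vortex Trajectories}\label{sec:traj}

\subsection{Three expanding vortices}
We start from the classical self-similar motions of three vortices \cite{Aref}. Take
$$
\gamma_1=1,\qquad\gamma_2=\mu,\qquad\gamma_3=-\frac\mu{1+\mu},\qquad\mu>0,
$$
so that \eqref{Q} holds. Denote the Hamiltonian by $H_3(z_3)$, and let $I(z_3)=\sum_{j<k\le3}\gamma_j\gamma_k|z_j-z_k|^2$. The quantity $t\ell I$ is conserved by \eqref{KR}. Hence along \eqref{sim}
\begin{equation}\label{HI}
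H_3'=0,\qquad \ell I'=-2(\re\Lambda)I .
\end{equation}
For small $\vartheta\ge0$, define $z_3^0$ by
$$
|z_3^0|^2=1-\mu\vartheta,\qquad|z_3^0-1|^2=1+\vartheta,\qquad\im z_3^0>0 .
$$
Then $I(z_3^0)=0$. Using $|z_3|^2$ and $|z_3-1|^2$ as coordinates, one sees that $dH_3$ and $dI$ are independent where these two numbers differ. So for $\vartheta>0$ the functions $H_3$ and $I$ are coordinates near $z_3^0$, and $z_3^0$ is at rest by \eqref{HI}. At $z_3=z_3^0$,
$$
\Lambda=i\Big[\gamma_1+\gamma_2+\gamma_3\Big(\frac1{\bar z_3}+\frac1{1-\bar z_3}\Big)\Big]=:\alpha+i\Omega,\qquad
\alpha=|\gamma_3|\im z_3^0\Big(\frac1{1-\mu\vartheta}-\frac1{1+\vartheta}\Big).
$$
Thus $\alpha>0$ for $\vartheta>0$. A passive particle solves $\ell z'=\mathcal U(z)$, where
$$
\mathcal U(z)=i\sum_{k\le3}\frac{\gamma_k}{\bar z-\bar z_k}-\V_1-\Lambda z .
$$
At a zero $p$ of $\mathcal U$ the derivative has the form $D\mathcal U(p)w=-\Lambda w+\mathfrak s\bar w$ with $\mathfrak s\in\CC$.

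\begin{lemma}\label{base}
Let $\mu_0>0$. For every sufficiently large $\nu$ there are $\mu\in(0,\mu_0)$, $\vartheta>0$ and a zero $p$ of $\mathcal U$ at which
\begin{equation}\label{nu}
|\mathfrak s|^2=\alpha^2+\beta^2,\qquad0<\beta<\Omega,\qquad\frac{2\Omega}{\Omega-\beta}=\nu .
\end{equation}
\end{lemma}

\begin{proof}
First let $\vartheta=0$. Then $z_3=e^{i\pi/3}$, $\Lambda=i\sum\gamma_k$ and $\V_1=-i\sum\gamma_kz_k$. Hence $\mathcal U=i\nabla\Psi$, where
$$
\Psi=\sum_{k\le3}\gamma_k\,\psi(|z-z_k|),\qquad \psi(r)=\log r-\frac{r^2}2 .
$$
We have $\Psi=\psi(|z|)+\mu\Psi_1+O(\mu^2)$ with $\Psi_1=\psi(|z-1|)-\psi(|z-z_3|)$, and $\psi'(1)=0$, $\psi''(1)=-2$. On the circle $z=e^{i(\pi/6+\phi)}$,
$$
\partial_\phi\Psi_1=-\frac1{\sqrt3-2\cos\phi}-\cos\phi=\frac{2\cos^2\phi-\sqrt3\cos\phi-1}{\sqrt3-2\cos\phi}.
$$
This even function of $\phi$ has two simple zeros, given by $\cos\phi=(\sqrt3-\sqrt{11})/4$. At one of them $\partial_\phi^2\Psi_1<0$. The implicit function theorem, applied to $(\partial_r\Psi,\mu^{-1}\partial_\phi\Psi)$, gives a critical point $p_\mu$ of $\Psi$ near it. The Hessian there has eigenvalues $-2+O(\mu)$ and $\mu\,\partial_\phi^2\Psi_1+O(\mu^2)$. These eigenvalues equal $-\Omega\mp|\mathfrak s|$. Since $\alpha=0$, the first two conditions in \eqref{nu} hold with $\beta=|\mathfrak s|$, and $2\Omega/(\Omega-\beta)\to\infty$ as $\mu\to0$.

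Fix a small $\mu_2<\mu_0$. For large $\nu$, this ratio is less than $\nu$ at $\mu_2$ and greater than $\nu$ at some $\mu_1\in(0,\mu_2)$. The zeros $p_\mu$ are nondegenerate. So they persist for small $\vartheta>0$, uniformly in $\mu\in[\mu_1,\mu_2]$, together with all the strict inequalities. The intermediate value theorem concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{pv}}
Apply Lemma \ref{base} with $\mu_0=\delta/3$ and $\nu=3\cdot2^K$, $K$ large. Set $\kappa=\Omega-\beta$ and $a=2\alpha/\kappa$, and choose $\chi$ with $e^{-2i\chi}\mathfrak s=\alpha+i\beta$. Then
\begin{equation}\label{match}
-\Lambda w+(\alpha+i\beta)\bar w=\kappa\big[(\nu-1)\im w-i(\re w+a\im w)\big].
\end{equation}
By Proposition \ref{linear} there are circulations $\tilde\gamma_4,\dots,\tilde\gamma_N$ for which the vector field $\mathcal W$ of \eqref{lin} realizes $X$ at a rate $a\tau$, with $\tau<1/(4L)$.

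Add to the three vortices new ones with circulations $\gamma_j=\eta^2\kappa\tilde\gamma_j$, $j\ge4$. Change $\gamma_3$ by $O(\eta^2)$ so that \eqref{Q} still holds. Keeping the functions $H_3$ and $I$ as before, introduce coordinates $(h,\iota,w)$ by
$$
H_3(z_3)=H_3(z_3^0)+\eta h,\qquad I(z_3)=\eta\iota,\qquad z_j=p+\eta e^{i\chi}w_j\quad(j\ge4).
$$
The full Hamiltonian is $H=H_0+\eta h+O(\eta^2)$, with a constant $H_0$ depending on $\eta$. So on compact sets $\{H=H_0\}$ is a regular level, given by a graph $h=O(\eta)$ over the variables $(\iota,\ell,w)$. The new vortices change the velocities of the first three by $O(\eta^2)$. By \eqref{HI} and \eqref{match}, system \eqref{sim} on this level converges, as $\eta\to0$, to
$$
\ell\,\iota'=-2\alpha\iota,\qquad\ell'=2\alpha-\ell,\qquad\ell\,w'=\kappa\mathcal W(w)+\iota\,w_*,
$$
where $w_*$ is a constant vector. The set $\{\iota=0,\ \ell=2\alpha\}$ is invariant and is normally contracted at rate $1>L\tau$. On it $w'=\mathcal W(w)/a$. Hence the limit system realizes $X$ at rate $\tau$, with $\pi=\pi(w)$. By openness the same is true for small $\eta>0$.

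For small $\eta$ we have $\sum_{j\ge2}|\gamma_j|<\delta$. Finally, dividing $\ell$ and all the circulations by $2\pi$ leaves \eqref{sim} unchanged and gives $m_1=1$. \qed

\section{A Priori Estimates on $[1,T]$}\label{sec:conf}

We now turn to the Euler equations. The corrected moments and the use of the energy in the next proof are ideas of \cite{Zb}; see also \cite{Mey}.

\begin{proposition}\label{confine}
Fix $N$, $A\ge1$ and $b\in(0,\frac12)$. There are $\ve_0,C>0$ with the following property. Let $\ve<\ve_0$, and consider a solution of \eqref{euler} made of $N$ vortices that satisfy \eqref{class} and $A^{-1}\le|m_j|\le A$. Suppose that $|\xi_j-\xi_k|\ge\sqrt t/A$ on $[1,T]$ for all $j\ne k$. Then on $[1,T]$ we have \eqref{conf} and
\begin{equation}\label{odeerr}
|\dot\xi_j-\V_j(\xi)|\le C\ve^2t^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Put
$$
h=\frac\ve{\sqrt t},\qquad r=\sqrt t\,h^b,\qquad\sigma=\frac{1-2b}4,\qquad\I=\sum_k\int|x-\xi_k|^2|\omega_k|,\qquad\mathsf K(x)=\frac i{2\pi\bar x}.
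$$
By continuity we may assume that each $\omega_j$ is supported within distance $4r$ of $\xi_j$, provided we then prove that it is supported within distance $2r$. Under this assumption $\I\le Cr^2$.

\medskip
\noindent\textbf{Step I: A corrected radius.}
A vortex does not move its own centre, because $\mathsf K$ is odd. Expand the other interactions around the centres. The linear terms integrate to zero, so
\begin{equation}\label{centre}
|\dot\xi_j-\V_j(\xi)|\le C\,\I\,t^{-3/2}.
\end{equation}
In particular $|\dot\xi_j|\le Ct^{-1/2}$. Fix $j$, move the origin to $\xi_j(t)$, and write $g=|\omega_j|$, $u=\mathsf K*\omega_j$ and $u_0=m_j\mathsf K$. Then $\int xg=0$. By the same expansion, the particles of $\omega_j$ move with velocity
$$
u(x)+\mathfrak s(t)\bar x+O\big((|x|^2+\I)t^{-3/2}\big),\qquad\mathfrak s=-i\sum_{k\ne j}\frac{\gamma_k}{(\bar\xi_j-\bar\xi_k)^2},
$$
where $|\mathfrak s|\le Ct^{-1}$ and $|\dot{\mathfrak s}|\le Ct^{-2}$. Define
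$$
\rho=|x|^2+\rho_1,\qquad\rho_1=|x|^2\re\Big(\frac{\mathfrak s\,\bar x^2}{i\gamma_j}\Big).
$$
For $|x|\le4r$ and small $\ve$ we have $\frac12|x|^2\le\rho\le2|x|^2$. The correction is chosen so that $u_0\cdot\nabla\rho=-2\re(\mathfrak s\bar x^2)=-(\mathfrak s\bar x)\cdot\nabla|x|^2$. The terms $\partial_t\rho_1$ and $(\mathfrak s\bar x)\cdot\nabla\rho_1$ are $O(|x|^4t^{-2})$. Hence along particle paths
\begin{equation}\label{drho}
\frac{d\rho}{dt}=(u-u_0)\cdot\nabla\rho+O\big(|x|(|x|^2+\I)t^{-3/2}\big).
\end{equation}
For a polynomial $\phi$, symmetrization gives $\int(u-u_0)\cdot\nabla\phi\,g=\pm\frac12\iint\mathcal K_\phi(x,y)g(x)g(y)$, where
$$
\mathcal K_\phi=\mathsf K(x-y)\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big)-\mathsf K(x)\cdot\nabla\phi(x)-\mathsf K(y)\cdot\nabla\phi(y).
$$

\medskip
\noindent\textbf{Step II: The second moment.}
Let $\mathcal E_k=\iint\log(|x-y|/\ve)\,\omega_k(x)\omega_k(y)$. The energy $\iint\log|x-y|\,\omega(x)\omega(y)$ is conserved. Its cross terms equal $m_km_l\log|\xi_k-\xi_l|+O(\I/t)$. By \eqref{centre}, the derivative of $\sum_{k<l}m_km_l\log|\xi_k-\xi_l|$ is $O(\I/t^2)$. Hence
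\begin{equation}\label{energy}
\Big|\sum_k\big(\mathcal E_k(t)-\mathcal E_k(1)\big)\Big|\le C\Big(\I(1)+\frac{\I(t)}t+\int_1^t\frac{\I(t')}{t'^2}\,dt'\Big)\le C .
\end{equation}
By \eqref{class}, $\mathcal E_k(1)\le C$, and the region $|x-y|<\ve$ contributes at least $-C$ to each $\mathcal E_k(t)$. Therefore $\iint\log_+(|x-y|/\ve)\,g(x)g(y)\le C$. We also have $\int|x|g\le C\iint|x-y|g(x)g(y)$. Split the last integral at $|x-y|=B\ve$, with $B\ge2$, and apply the Cauchy--Schwarz inequality to the outer part. This gives
$$
\Big(\int|x|g\Big)^2\le CB^2\ve^2+\frac{C\,\I}{\log B}.
$$

Now $\mathcal K_{|x|^2}=0$ and $|\mathcal K_{\rho_1}|\le C|x||y|/t$. To check the latter bound, assume $|y|\le|x|$. If $|y|\le|x|/2$, use $|\mathsf K(x-y)-\mathsf K(x)|\le C|y|/|x|^2$. Otherwise use the mean value theorem for $\nabla\rho_1$. By \eqref{drho},
$$
\frac d{dt}\int\rho g\le\frac Ct\Big(B^2\ve^2+\frac\I{\log B}+h^b\,\I\Big).
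$$
The sum $\mathcal M$ of the integrals $\int\rho g$ over $j$ is comparable to $\I$. Taking $B$ large and then $\ve$ small, we get $t\dot{\mathcal M}\le\sigma\mathcal M+C\ve^2$. Hence
\begin{equation}\label{second}
\I\le C\ve^2t^\sigma .
\end{equation}
Together with \eqref{centre}, this gives \eqref{odeerr}.

\medskip
\noindent\textbf{Step III: Higher moments.}
Let $\mathcal M_k=\int\rho^kg$, and take $\phi=\rho^k$ with $k\ge3$. Since $\int xg=0$, we may add
$$
(D\mathsf K(x)y)\cdot\nabla\phi(x)+(D\mathsf K(y)x)\cdot\nabla\phi(y)
$$
to $\mathcal K_\phi$ without changing its integral. The new kernel is symmetric, and for $|y|\le|x|$ it is bounded by $C_k|y|^2|x|^{2k-4}$. This follows from the same two cases as before, now using
\begin{equation}\label{taylor}
|\mathsf K(x-y)-\mathsf K(x)+D\mathsf K(x)y|\le C\frac{|y|^2}{|x|^3}\qquad\hbox{for }|y|\le\tfrac12|x| .
\end{equation}
Thus \eqref{drho} gives $\dot{\mathcal M}_k\le C_k\,\I\,\mathcal M_{k-2}+C_kh^bt^{-1}\mathcal M_k$. Since $h^bt^{-1}$ is integrable, \eqref{second} and induction yield $\mathcal M_k\le C_k(\ve t^{\frac12+\sigma})^k$ for odd $k$. Using $t^\sigma\le h^{-2\sigma}$ and fixing an odd $k\ge2/\sigma$, we obtain
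\begin{equation}\label{tail}
\int_{|x|\ge r/4}g\le C\big(h^{1-2b}t^\sigma\big)^k\le Ch^{2\sigma k}\le Ch^4 .
\end{equation}

\medskip
\noindent\textbf{Step IV: The support.}
At $t=1$ we have $\rho<r^2$ on the support. Suppose that a particle reaches $\rho=r^2$, so that $r/2\le|x|\le2r$. Write
$$
(u-u_0)(x)=\int\big[\mathsf K(x-y)-\mathsf K(x)+D\mathsf K(x)y\big]\,\omega_j(y)\,dy .
$$
For $|y|\le|x|/2$ we use \eqref{taylor}. For $|y|>|x|/2$, the last two terms in the bracket are $O(|y|^2r^{-3})$. For the first term we use \eqref{tail} and the elementary bound $\||\mathsf K|*|f|\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}$. Hence $|u-u_0|\le C(\I r^{-3}+\ve^{-1}h^2)$. By \eqref{drho} and \eqref{second}, for small $\ve$,
$$
\frac{d\rho}{dt}\le C\big(h^{6\sigma}+h^{1-b}+h^b\big)\frac{r^2}t<(1-b)\frac{r^2}t=\frac{d(r^2)}{dt}.
$$
This is impossible at the first time at which $\rho=r^2$. So $\rho<r^2$ on the support, and there $|x|\le2r$.
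\end{proof}

\section{Proof of Theorem \ref{main}}\label{conclusion}

Take the circulations $m$ and the objects $H_0$, $\tau$, $\Sigma$, $\pi$, $Y$ given by Theorem \ref{pv}, and set $P=\mathsf P\circ(\pi|_\Sigma)^{-1}$. This is a $C^1$ embedding. No two of its values are similar, because $\pi$ depends only on $z$.

For circulations $\tilde m$ near $m$ that satisfy \eqref{Q}, we use as coordinates near $\Sigma$ the Hamiltonian $H$ and the variables $y=(\iota,\ell,w)$ of Section \ref{sec:traj}. Write $\pp=(\tilde m,H)$ and $\pp_0=(m,H_0)$. Then \eqref{sim} takes the form $y'=Z_\pp(y)$, $\pp'=0$. For $\pp$ near $\pp_0$ the field $Z_\pp$ realizes $X$, with a manifold $\Sigma_\pp$ and a field $Y_\pp$ that depend continuously on $\pp$ in $C^1$. By Definition \ref{def}(ii), there are $c_0\in(L\tau,\frac12)$, $s_0>0$ and a neighbourhood $\mathcal N$ of $\Sigma$ such that
\begin{equation}\label{contr}
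\dist\big(\varphi^{s_0}_{Z_\pp}(y),\Sigma_\pp\big)\le e^{-c_0s_0}\dist(y,\Sigma_\pp)\qquad\hbox{for }y\in\mathcal N\hbox{ and }\pp\hbox{ near }\pp_0 .
\end{equation}

\medskip
\noindent\textbf{Proof of (b).}
Define $y(s)$ and $\pp(s)$ from the centres of the Euler solution through \eqref{simvar}. As long as they stay near $\Sigma$ and $\pp_0$, the centres are separated by a fixed multiple of $\sqrt t$, and Proposition \ref{confine} applies after enlarging $A$. By \eqref{odeerr},
\begin{equation}\label{pert}
y'=Z_\pp(y)+O(\ve^2e^{-s/2}),\qquad\pp'=O(\ve^2e^{-s/2}).
\end{equation}
Hence $|\pp-\pp_0|\le C(\delta_*+\ve^2)$. Iterating \eqref{contr} for $\pp_0$ then gives $\dist(y,\Sigma)\le C(\delta_*+\ve^2)$. In both bounds the coefficient of $\delta_*$ is independent of $A$ and $b$. So if $\delta_*$ and then $\ve$ are small, \eqref{conf} and \eqref{pert} hold for all time.

It follows that $\pp(s)=\pp_\infty+O(\ve^2e^{-s/2})$, so we may replace $\pp$ by $\pp_\infty$ in the first equation of \eqref{pert}. Let $D(s)=\dist(y(s),\Sigma_{\pp_\infty})$. By \eqref{contr},
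$$
D(s+s_0)\le e^{-c_0s_0}D(s)+C\ve^2e^{-s/2},\qquad\hbox{so}\qquad D(s)\le CD_0e^{-c_0s},\quad D_0:=D(0)+\ve^2 .
$$
Put $\tilde Y=Y_{\pp_\infty}$ and $p(s)=\pi(y(s))$. Then $|p'-\tau\tilde Y(p)|\le CD_0e^{-c_0s}$. The curve $\varphi_{\tilde Y}^{-\tau s}(p(s))$ has speed at most $CD_0e^{(L\tau-c_0)s}$, so it converges to a point $q\in M$. Moreover
\begin{equation}\label{phase}
\dist\big(p(s),\varphi_{\tilde Y}^{\tau s}(q)\big)\le CD_0\int_s^\infty e^{L\tau(s'-s)}e^{-c_0s'}\,ds'\le CD_0e^{-c_0s}.
\end{equation}
Let $\tilde P=\mathsf P\circ(\pi|_{\Sigma_{\pp_\infty}})^{-1}$. The centre of vorticity $x_c$ is conserved by \eqref{euler}, so \eqref{recon} gives
\begin{equation}\label{final}
\big|\xi_j(t)-x_c-\sqrt t\,e^{i\theta(t)}\tilde P_j\big(\varphi_{\tilde Y}^{\tau\log t}(q)\big)\big|\le CD_0\,t^{\frac12-c_0}.
\end{equation}
Since $c_0<\frac12$, this proves (b).

\medskip
\noindent\textbf{Proof of (a).}
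Given $q_0\in M$ and $H_1$ near $H_0$, take the data \eqref{data} with $x_c=0$, $\theta(1)=0$, $y(0)=(\pi|_\Sigma)^{-1}(q_0)$ and $\pp(0)=(m,H_1)$. The proof of (b) produces a point $q$ and a limit $H_\infty$ of the Hamiltonian. They depend continuously on $(q_0,H_1)$. Indeed, the Euler solution does so on bounded time intervals, and the limits defining $q$ and $H_\infty$ are uniform.

By \eqref{pert}, $|H_\infty-H_1|\le C_1\ve^2$. If $|H_1-H_0|\le C_1\ve^2$, then $D_0\to0$ uniformly as $\ve\to0$, and so $\dist(q,q_0)\to0$ uniformly by \eqref{phase}. Let $q_*\in M$ be given, and use normal coordinates centred at $q_*$ on a closed ball $\mathcal B$ of fixed small radius. For small $\ve$ the continuous map
$$
(q_0,H_1)\mapsto(q_0-q,\ H_0+H_1-H_\infty)
$$
sends $\mathcal B\times[H_0-C_1\ve^2,H_0+C_1\ve^2]$ into itself. By Brouwer's theorem it has a fixed point, at which $q=q_*$ and $H_\infty=H_0$. For this solution $\tilde Y=Y$, $\tilde P=P$ and $D_0=\ve^2$. Thus \eqref{final} is \eqref{track}.

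For the last assertion we use \cite[Theorem 1.1]{YY}: if $W$ is a radial nonincreasing profile and $f$ is a compactly supported rearrangement of $W$, then
$$
\iint\log|x-y|\,\big(f(x)f(y)-W(x)W(y)\big)\ge c_W\inf_{x_0\in\R^2}\|f-W(\cdot-x_0)\|_{L^1}^2
$$
with $c_W>0$. By \eqref{energy} and \eqref{second}, $\sum_j(\mathcal E_j(t)-\mathcal E_j(1))\le C\ve^2$. We apply the inequality to each $f=m_j^{-1}\ve^2\omega_j(\ve\,\cdot,t)$ and conclude. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
Apply (a) with all $W_j=W$ and with the point $\varphi_Y^{-2\tau\log\ve}(q)$. The function $\ve^2\omega(\mathring\xi_1+\ve x,1+\ve^2t)$ solves \eqref{euler}. Its value at $t=0$ is the sum of $W$ and of translates of $m_jW$, $j\ge2$. It satisfies \eqref{weak}, by \eqref{conf} and \eqref{track}. If $Y$ has no zeros, the orbit of $q$ has infinitely many limit points, and these give pairwise non-similar configurations. A sum of $N$ Dirac masses has only finitely many labellings, so there is no limit modulo rotations.
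\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
A complete orbit of \eqref{sim} on $\Sigma$ gives a solution of \eqref{KR} on $t>0$, through \eqref{recon} with $x_c=0$ and $d\theta/ds=\im\Lambda/\ell$. System \eqref{KR} is invariant under $\xi(t)\mapsto\bar\xi(-t)$.
\end{proof}

\appendix
\section{Slow Manifolds and Quadratic Systems}\label{app}

\begin{proof}[Proof of Lemma \ref{slow}]
Replacing $y$ by $y-h(x)$, we may assume $h=0$. Multiply $f_\eta$ and $g_\eta-\mathcal Ay$ by a cutoff equal to $1$ near $\Sigma\times\{0\}$, and regard $x$ as a point of a large torus. The system is then a small $C^1$ perturbation of $x'=0$, $y'=\mathcal Ay$. By the persistence theorem it has an invariant graph $y=h_\eta(x)$, with $h_\eta\to0$ in $C^1$, which is normally contracted at a rate independent of $\eta$.

The flow on the graph is $x'=\eta f_\eta(x,h_\eta(x))$, and $f_\eta(x,h_\eta(x))\to f(x,0)$ in $C^1$ near $\Sigma$. A second application of the persistence theorem gives an invariant manifold inside the graph, on which Definition \ref{def}(i) holds at rate $\eta\tau$. The linearized flow on its normal bundle is block triangular. One diagonal block acts along the graph and the other transversally to it. Both contract at rates larger than $L\eta\tau$, which gives (ii).
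\end{proof}

\begin{proof}[Proof of Proposition \ref{network}]
We pass through a sequence of systems, each of which realizes $X$.

\medskip
\noindent\textbf{Step I: A field in Euclidean space.}
Embed $M$ in some $\R^d$, with nearest point projection $\pi$, and put $L_1=L+1$. The field $Z(x)=X(\pi x)-L_1(x-\pi x)$ realizes $X$ at rate $1$. By Sard's theorem we can add a small constant vector, and shrink the domain, so that $Z$ has finitely many zeros, all nondegenerate. After a further $C^1$-small change, $Z(x)=A_p(x-p)$ on a small closed ball $\mathcal B_p$ around each zero $p$, and these balls are disjoint.

\medskip
\noindent\textbf{Step II: A gradient for an indefinite metric.}
The field $(Z(x),-L_1y)$, with $y\in\R^d$, also realizes $X$. We claim that near $y=0$ it equals $B^{-1}\nabla\Phi$, for a smooth function $\Phi$ and a smooth invertible symmetric matrix $B(x,y)$.

Every real square matrix is conjugate to its transpose through a real symmetric matrix \cite{TZ}. So there are invertible symmetric matrices $B_p$ such that $B_pA_p$ is symmetric. Choose a smooth function $\Phi_0(x)$ and a smooth symmetric matrix $B_0(x)$ which on $\mathcal B_p$ equal $\frac12(x-p)\cdot B_pA_p(x-p)$ and $B_p$. Let $\psi_p$ be a cutoff supported in $\mathcal B_p$, with $0\le\psi_p\le1$ and $\psi_p=1$ near $p$. Set
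$$
\chi=1-\sum_p\psi_p,\qquad E=-\sum_p\psi_pB_p^{-1},\qquad\Phi=\Phi_0+\chi\,y\cdot Z-\frac{L_1}2\,y\cdot Ey ,
$$
and $r=\nabla_x\Phi-B_0Z+L_1\chi y$. The vector $r$ vanishes when $x$ is near a zero of $Z$. It also vanishes when $y=0$ and $x\in\mathcal B_p$. With $e=Z/|Z|^2$, the symmetric matrix
$$
B=\begin{pmatrix}B_0+re^T+er^T-(r\cdot Z)ee^T&\chi\,\mathrm{Id}\\ \chi\,\mathrm{Id}&E\end{pmatrix}
$$
is therefore smooth, and it maps $(Z,-L_1y)$ to $\nabla\Phi$. It is invertible at $y=0$. Indeed, outside the balls $\chi=1$ and $E=0$. In $\mathcal B_p$ the upper left block is $B_p$, and its Schur complement is $-(\psi_p+(1-\psi_p)^2)B_p^{-1}$. This proves the claim. We rename $(x,y)$ as $x$.

\medskip
\noindent\textbf{Step III: A constant metric.}
The tensor $B-\mathrm{Id}$ is a finite sum of terms $\phi\,(dl)^2$, with $\phi$ smooth and $l$ linear. For symmetric products,
$$
\phi\,(dl)^2=d(\phi l)\,dl-d\phi\,d(l^2/2),\qquad 4\,df_1\,df_2=\big(d(f_1+f_2)\big)^2-\big(d(f_1-f_2)\big)^2 .
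$$
Hence $B=\mathrm{Id}+Df^T\mathcal E\,Df$ for a smooth vector-valued $f$ and a constant diagonal matrix $\mathcal E$ with entries $\pm1$. The matrix $G=\mathcal E+Df\,Df^T$ has determinant $\pm\det B\ne0$, and $B^{-1}=\mathrm{Id}-Df^TG^{-1}Df$. Consider
$$
x'=\nabla_x\Psi,\qquad y'=\mathcal E\nabla_y\Psi,\qquad\Psi=\eta\Phi(x)-\tfrac12\big(y-f(x)\big)\cdot G(x)^{-1}\big(y-f(x)\big).
$$
With $y=f(x)+\eta w$ this becomes
$$
x'=\eta\big[\nabla\Phi+Df^TG^{-1}w+O(\eta)\big],\qquad w'=-w-Df\,\nabla\Phi+O(\eta).
$$
The reduced field is $B^{-1}\nabla\Phi$. By Lemma \ref{slow}, and after renaming, $X$ is realized by a system
\begin{equation}\label{grad}
x'=\mathcal D\nabla\Phi(x),\qquad\mathcal D\hbox{ constant, diagonal and invertible}.
\end{equation}

\medskip
\noindent\textbf{Step IV: A cubic potential.}
Translate so that $0\notin\Sigma$, and multiply $\Phi$ by a cutoff which equals $1$ near $\Sigma$ and vanishes near $0$. Approximate the result in $C^2$ on a large ball by a polynomial, and subtract its small affine part at $0$. We may thus assume that $\Phi$ is a polynomial with no terms of degree less than two.

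Suppose that its degree is $k\ge4$. Write each monomial of degree $k$ as a product of two monomials of degrees between $2$ and $k-2$, and each product as a difference of squares. This gives $\Phi=\Phi_1+\frac12\sum_l\sigma_lf_l^2$, where $\sigma_l=\pm1$, $\deg\Phi_1<k$, and the terms of $f_l$ have degrees between $2$ and $k-2$. The potential
$$
\Psi=\Phi_1(x)+\sum_l\sigma_l\big(y_lf_l(x)-\tfrac12y_l^2\big)
$$
has degree less than $k$ and no terms of degree less than two. The system
$$
x'=\eta\mathcal D\nabla_x\Psi,\qquad y_l'=\sigma_l\partial_{y_l}\Psi=f_l-y_l
$$
has the form \eqref{grad}, and its reduced field is $\mathcal D\nabla\Phi$. By Lemma \ref{slow} and induction, we may assume $\deg\Phi\le3$.

\medskip
\noindent\textbf{Step V: A diagonal nonlinearity.}
Cubes of linear forms span the cubic forms. So $\Phi=\Phi_2+\frac13\sum_lf_l^3$, with $\Phi_2$ a quadratic form and each $f_l$ linear. Consider $x'=\eta^2\mathcal D\nabla_x\Psi$, $y'=\eta\nabla_y\Psi$, where
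$$
\Psi=\Phi_2(x)+\frac\eta3\sum_ix_i^3+\sum_l\Big(\frac{y_l^3}3-\frac{(y_l-f_l(x))^2}{2\eta}\Big).
$$
With $y_l=f_l(x)+\eta w_l$ this becomes
$$
x'=\eta^2\mathcal D\Big[\nabla\Phi_2+\sum_lw_l\nabla f_l+O(\eta)\Big],\qquad w_l'=f_l^2-w_l+O(\eta).
$$
The reduced field is again $\mathcal D\nabla\Phi$. By Lemma \ref{slow}, $X$ is realized by a system
$$
q_j'=D_j\Big(c_jq_j^2+\sum_kA_{jk}q_k\Big),\qquad D_j,c_j\ne0,\quad A_{jk}=A_{kj}.
$$
In the variables $v_j=D_jc_jq_j$ this is \eqref{net}, with $S_{jk}=D_j^2c_j\,A_{jk}\,D_k^2c_k$ and $\mu_k=D_k^{-3}c_k^{-2}$.
\end{proof}

\end{document}
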